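\documentclass{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Vol}{\operatorname{Vol}}

\title[Quantitative spectral gaps for forms]{Quantitative spectral gaps for differential forms under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a closed Riemannian $n$-manifold with sectional curvature at least $-1$, diameter at most $D$ and volume at least $v$, where $0<v\leq 1$. We show that in every degree the $k$-th positive eigenvalue of its Hodge Laplacian is at least $cv^{\gamma}k^{2/n}$, with $c,\gamma>0$ depending only on $n$ and $D$. This proves a conjecture of Lott, with polynomial dependence on the volume. The bound comes with a pointwise estimate for primitives of exact forms. The main step is an induction over collapsing scales, resembling Eriksson-Bique's construction of bi-Lipschitz embeddings, in which we patch together integral chain homotopies.
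\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

A classical question in spectral geometry asks which geometric bounds keep the positive spectrum of a Laplacian away from zero. For functions, a lower Ricci curvature bound and a diameter bound are enough \cite{liyau}. For differential forms they are not, since collapse can create small eigenvalues even when the curvature is bounded \cite{cc90}. One therefore adds a volume bound.

\begin{definition}
For $n\geq 2$, $D\geq 1$ and $0<v\leq 1$, let $\cM(n,D,v)$ be the class of closed connected Riemannian $n$-manifolds $M$ with
$$\sec\geq -1,\qquad \diam(M)\leq D,\qquad \Vol(M)\geq v.$$
We write $\lambda_{p,k}(M)$ for the $k$-th positive eigenvalue, counted with multiplicity, of $dd^*+d^*d$ on $p$-forms.
\end{definition}

Colbois and Courtois \cite{cc90} bounded $\lambda_{p,1}$ from below when the curvature is also bounded from above. The following conjecture, which goes back to Lott \cite{lott04} (see also \cite{annetak,huangzhang}), asserts that the upper bound is unnecessary.

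\begin{conjecture}[Lott]\label{conj:lott}
There is a constant $c(n,D,v)>0$ such that $\lambda_{p,1}(M)\geq c(n,D,v)$ for all $M\in\cM(n,D,v)$ and all $p$.
\end{conjecture}

Manifolds in this class have no common lower bound on their injectivity radii, and they can converge to singular spaces. Moreover, in intermediate degrees the Weitzenb\"ock term is not controlled by a lower sectional curvature bound. We prove the conjecture in the following stronger form.

\begin{theorem}\label{thm:eigen}
There are constants $c=c(n,D)>0$ and $\gamma=\gamma(n,D)$ such that
$$\lambda_{p,k}(M)\geq c\,v^{\gamma}\,k^{2/n}$$
for all $M\in\cM(n,D,v)$, all $0\leq p\leq n$ and all $k\geq1$.
\end{theorem}

The case $k=1$ follows from a pointwise estimate. Throughout, $|xy|$ is the Riemannian distance between $x$ and $y$.

\begin{theorem}\label{thm:primitive}
There are constants $C=C(n,D)$ and $\gamma=\gamma(n,D)$ with the following property. If $M\in\cM(n,D,v)$ and $\omega$ is a smooth exact form on $M$, then $\omega=d\eta$ for a smooth form $\eta$ satisfying
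\begin{equation}\label{eq:riesz}
|\eta(x)|\leq Cv^{-\gamma}\int_M\frac{|\omega(y)|}{|xy|^{n-1}}\,dy\qquad\text{for all }x\in M.
\end{equation}
Moreover, $\|\eta\|_{L^q}\leq Cv^{-\gamma}\|\omega\|_{L^q}$ for every $1\leq q\leq\infty$.
\end{theorem}

\noindent\textbf{Remark:} The power of $k$ in Theorem \ref{thm:eigen} is optimal by Weyl's law. A power of $v$ is unavoidable, and its exponent has to grow with $n$; see Section \ref{sec:bundles}. We do not determine the best exponent.
\medskip

The dependence on $v$ is polynomial because the central step does not involve the volume at all. It concerns chains whose simplices are tuples of points at mutual distance at most $s$. Roughly, a ball of radius $r$ is \emph{tame} if, for every $s$, these chains can be contracted up to an error of bounded rank by an integer matrix whose norm is polynomial in $r/s$. Definition \ref{def:tame} makes this precise.

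\begin{theorem}\label{thm:tame}
There is a constant $A=A(n)$ such that, in a closed connected Riemannian $n$-manifold with $\sec\geq-1$, every ball of radius at most $1/100$ is $A$-tame.
\end{theorem}

\subsection{Outline of method}

Eriksson-Bique \cite{eb} constructed bi-Lipschitz embeddings of bounded curvature manifolds with constants that are insensitive to collapse. His scheme is to pass to the next collapsing scale, cover the space there by boundedly many balls of a strictly simpler type, and combine the solutions on these balls by a doubling lemma. The type can improve only boundedly often, so the losses stay bounded however far apart the scales are.

We apply a similar scheme to chain homotopies to prove Theorem \ref{thm:tame}. The algebraic models of \cite{eb} require an upper curvature bound. Here we measure the type of a ball by the number of well separated long geodesics leaving its points, as in Gromov's bound on Betti numbers \cite{gromov}. Between two collapsing scales we move chains by gradient flows. We choose all these flows with the same concavity constant, so that their composition has a bounded Lipschitz constant. Each use of our doubling lemma raises the norm of the homotopy to a fixed power, and the bounded depth of the induction keeps the result polynomial. Cramer's rule then solves the discrete equation $\delta G=F$ with polynomial bounds and with control of supports.

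We pass from cochains to forms by telescoping Whitney forms over all dyadic scales, and we do so twice. The first time, we use the volume bound to span small tuples by Lipschitz simplices. This solves $d\beta=\omega$ in the supremum norm, again with control of supports. It does not yet give an $L^2$ estimate, because integration over a simplex is not bounded on $L^2$. Together with Poincar\'e duality, however, it lets us replace each $k$-simplex by a bounded $(n-k)$-form. Telescoping a second time with these forms gives \eqref{eq:riesz}.

\subsection{Previous work}

Under two-sided sectional curvature bounds, quantitative forms of the result of \cite{cc90} were studied by Chanillo and Treves \cite{ct} and by Mantuano \cite{mantuano}. The small eigenvalues produced by collapse are analyzed in \cite{cc00,lott02}, and examples with only a lower curvature bound appear in \cite{lott04,annetak}. Honda and Mondino \cite{hm} proved a uniform gap for one-forms on four-manifolds, assuming a two-sided Ricci bound along with diameter and volume bounds. Upper bounds for the eigenvalues are obtained in \cite{lott18,bmt,bm}. Conjecture \ref{conj:lott} would also follow from the bi-Lipschitz version of Perelman's stability theorem, which is discussed as a conjecture in \cite{eb}. We use no stability theorem.

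Several ingredients have earlier sources. The counting and recentering in Section \ref{sec:descent} follow Gromov \cite{gromov}, and Weiss \cite{weiss} gave a homotopy version of Gromov's theorem. The new content of Theorem \ref{thm:tame} is the control of mesh and norm. Uniform local contractibility in $\cM(n,D,v)$, and the volume argument behind it, are due to Grove and Petersen \cite{gp}. Lipschitz contractions were built from gradient flows by Mitsuishi and Yamaguchi \cite{my}; see also \cite{fmy}. We give a direct proof because we need polynomial constants. The passage from cochains to forms goes back to Whitney \cite{whitney}, and we use it in the Alexander--Spanier form found in \cite{cm}. Estimates of the shape \eqref{eq:riesz} are known for forms on convex Euclidean domains \cite{il}, and for functions on Ahlfors regular, linearly locally contractible manifolds \cite{semmes}.

\subsection{Open problems}

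Our argument does not bound the \emph{number} of small eigenvalues independently of the volume. Theorem \ref{thm:tame} suggests the following spectral strengthening of Gromov's theorem, which we have not been able to prove.

\begin{conjecture}
There are constants $k_0(n,D)$ and $c(n,D)>0$ such that $\lambda_{p,k}(M)\geq ck^{2/n}$ for all $k\geq k_0$ and all $M\in\cM(n,D,v)$, whatever the value of $v$.
\end{conjecture}

We also do not know whether the exponent $\gamma$ in Theorem \ref{thm:eigen} can be chosen independently of $D$.

\subsection{Outline}

Section \ref{sec:examples} contains two examples, which are not used in the proofs. Section \ref{sec:tools} sets up gradient flows, the doubling lemma and the telescoping formula. Section \ref{sec:construction} proves Theorem \ref{thm:tame}, then the supremum estimate, and finally Theorems \ref{thm:primitive} and \ref{thm:eigen}. A standard smoothing lemma is recalled in the appendix.

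\section{Two key examples}\label{sec:examples}

\subsection{Lens spaces}

A lens space $S^3/\Z_m$ has curvature $1$ and volume $2\pi^2/m$. Its cellular chain complex is
$$\Z\xrightarrow{\ 0\ }\Z\xrightarrow{\ m\ }\Z\xrightarrow{\ 0\ }\Z.$$
As the space collapses, the ranks stay bounded and the entries grow like the inverse of the volume. These are the two features recorded by tameness. Both are needed, since the inverse of a large matrix with bounded integer entries can be exponentially large in the size of the matrix.

\subsection{Circle bundles over tori}\label{sec:bundles}

This example is of the kind studied in \cite{cc00}. Let $n=2m+1$ and let $N\geq1$ be an integer. Let $B$ be the $m\times m$ matrix with $1$ on the diagonal, $N$ directly above it, and $0$ elsewhere. Take the circle bundle over $\R^{2m}/\Z^{2m}$ with a connection form $\vartheta$ of fiber integral one such that $d\vartheta=\sum B_{ij}\,dx_i\wedge dy_j$. Put $\theta=\vartheta/N$ and use the metric $|dx|^2+|dy|^2+\theta^2$. Its volume is $1/N$.

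The singular value decomposition gives an orthonormal coframe $\xi_i,\zeta_i$ of constant forms on the torus with $d\theta=\sum b_i\,\xi_i\wedge\zeta_i$ and $2\geq b_1\geq\dots\geq b_m>0$. Hence the curvature and the diameter are bounded in terms of $n$. Since $B^{-1}$ has an entry $\pm N^{m-1}$, we have $b_m\leq N^{-m}$.

Both $d$ and $d^*$ preserve the forms with constant coefficients in the coframe $\theta,\xi_i,\zeta_i$, and on these forms they are pointwise adjoint. For $\alpha=\theta\wedge\xi_1\wedge\dots\wedge\xi_{m-1}$ this gives $d^*\alpha=0$ and $d^*d\alpha=b_m^2\alpha$. Thus $\lambda_{m,1}\leq\Vol^{\,n-1}$. After a fixed rescaling, we see that Theorem \ref{thm:eigen} requires $\gamma\geq n-1$ when $n$ is odd and $D$ is large enough.

\section{Frequently used results}\label{sec:tools}

From now on $M$ is a closed connected $n$-manifold with $\sec\geq-1$ and $\diam(M)\leq D$. No volume bound is assumed until Section \ref{sec:contract}. The letters $c,C$ denote positive constants that depend only on $n$ and $D$ and may change between occurrences. Balls $B(x,r)$ are closed, and a \emph{$t$-net} is a maximal $t$-separated subset.

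By Bishop--Gromov comparison, $\Vol B(x,r)\leq Cr^n$ for all $r$, and $\Vol B(x,r)\geq c\Vol(M)r^n$ for $r\leq1$. A $t$-separated subset of a ball of radius $r\geq t$ has at most $C(r/t)^n$ points. For $r\leq 1$ this last constant depends only on $n$.

\subsection{Gradient flows}

A function $f$ is \emph{$\Lambda$-concave} if its restriction to every unit speed geodesic, with parameter $t$, becomes concave after subtracting $\Lambda t^2/2$. Infima that are finite preserve this property. We quote the following facts from \cite[Sections 1 and 2]{petrunin}.

\begin{lemma}\label{lem:flow}
Let $f\colon M\to\R$ be $1$-Lipschitz and $\Lambda$-concave. Its gradient flow $\Phi_t\colon M\to M$ exists for all $t\geq0$, with $\Phi_0=\mathrm{id}$. The curves $t\mapsto\Phi_t(x)$ are $1$-Lipschitz and the maps $\Phi_t$ are $e^{\Lambda t}$-Lipschitz. For all $x,z\in M$ and almost every $t$,
\begin{equation}\label{eq:evi}
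\frac{d}{dt}|\Phi_t(x)\,z|^2\leq 2\bigl(f(\Phi_t(x))-f(z)\bigr)+\Lambda|\Phi_t(x)\,z|^2.
\end{equation}
\end{lemma}

A \emph{$\Lambda$-deformation of duration $T$} is obtained by running finitely many such flows one after another, for a total time $T$. Its trajectories are $1$-Lipschitz, and any portion of duration $t$ is an $e^{\Lambda t}$-Lipschitz map.

We will use distance functions that are rounded off near their base points. For $a\in M$ and $0<b\leq1$ put
$$f_{a,b}(x)=\begin{cases}|ax|,&|ax|\geq b,\\ (|ax|^2+b^2)/(2b),&|ax|\leq b.\end{cases}$$
This function is $1$-Lipschitz. It is $(2/b)$-concave by Hessian comparison, since $\min(1,u/b)\coth u\leq2/b$ for $u>0$. Suppose that $|za|\geq b$, and let $\zeta$ be the initial unit vector of a minimizing geodesic from $z$ to $a$. The first variation inequality and concavity give
\begin{equation}\label{eq:first}
f_{a,b}(\exp_z(u\xi))\leq|za|-u\langle\xi,\zeta\rangle+u^2/b
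\end{equation}
for all $u\geq0$ and all unit vectors $\xi\in T_zM$.

\subsection{Chains and the doubling lemma}

A \emph{$k$-simplex} is an ordered tuple $\sigma=(x_0,\dots,x_k)$ of points of $M$, with repetitions allowed. For $U\subset M$ and $s>0$, let $C_k(U,s)$ be the real vector space whose basis consists of the $k$-simplices in $U$ of diameter at most $s$. We call $s$ the \emph{mesh}. The boundary $\partial$ is the usual alternating sum of faces, and $C_{-1}=0$.

A linear map between such spaces is \emph{integral} if its matrix has integer entries. Its norm is the operator norm for the $\ell^1$ norms. Inclusions are denoted by $1$.

\begin{definition}\label{def:tame}
Let $A\geq1$. A ball $B(x,r)$ is \emph{$A$-tame} if for every $s>0$ there are integral maps
$$h\colon C_k(B(x,r),s)\to C_{k+1}(B(x,50r),As),\qquad0\leq k\leq n,$$
of norm at most $(2+r/s)^A$, such that $1-\partial h-h\partial$ has rank at most $A$ in each of these degrees. We call $1-\partial h-h\partial$ the \emph{defect} of $h$.
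\end{definition}

For example, on $B(y,\rho)$ the cone $h(x_0,\dots,x_k)=(y,x_0,\dots,x_k)$ has norm one, takes values of mesh $2\rho$, and has a defect of rank at most one. The next lemma plays the role of the doubling lemma of \cite{eb}. Its proof is a Mayer--Vietoris argument modulo maps of bounded rank.

\begin{lemma}[Doubling lemma]\label{lem:doubling}
Given $A\geq1$ and $0<\epsilon<1$, there is $A'=A'(n,D,A,\epsilon)\geq1$ with the following property. Suppose that every ball $B(a,t)$ with $a\in B(y,\rho)$ and $t\leq\epsilon\rho$ is $A$-tame. Then for $s\leq\rho/A'$ there are integral maps
$$h\colon C_k(B(y,\rho),s)\to C_{k+1}(M,A's),\qquad0\leq k\leq n,$$
of norm at most $(2+\rho/s)^{A'}$, whose defect has rank at most $A'$. All vertices of $h(x_0,\dots,x_k)$ lie within $51\epsilon\rho$ of $x_0$. For $\rho\leq1$, the constant $A'$ can be chosen independently of $D$.
\end{lemma}

\begin{proof}
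In this proof ``bounded'' means bounded in terms of the data allowed for $A'$. We write $S\equiv S'$ when $S-S'$ has bounded rank. Put $t_k=100^{k-n}\epsilon\rho$ and $u=t_0/4$, and assume $s\leq u$. Choose a $u$-net $N$ of $B(y,\rho)$, whose cardinality is bounded, and a map $\pi\colon B(y,\rho)\to N$ with $|x\,\pi(x)|\leq u$.

Consider the tuples $\tau=(a_0,\dots,a_k)$ in $N$, with $k\leq n$, for which $U_\tau=\bigcap_iB(a_i,2u)$ is nonempty. Include the empty tuple, with $k=-1$ and $U_\emptyset=M$, and for these tuples use the convention $\partial(a_0)=\emptyset$. Put $h_\emptyset=-1$. We construct integral maps
$$h_\tau\colon C_j(U_\tau,s)\to C_{j+k+1}(B(a_0,50t_k),A^{k+1}s),\qquad j+k\leq n,$$
such that
\begin{equation}\label{eq:zigzag}
\partial h_\tau+(-1)^kh_\tau\partial+h_{\partial\tau}\equiv0.
\end{equation}
Here $h_{\partial\tau}$ is the alternating sum of the maps attached to the faces of $\tau$, whose domains all contain $C_j(U_\tau,s)$. Equation \eqref{eq:zigzag} holds for $k=-1$, with $h_{\partial\emptyset}=0$.

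Let $k\geq0$. The map $h_{\partial\tau}$ takes $C_j(U_\tau,s)$ into $C_{j+k}(B(a_0,t_k),A^ks)$. For $k=0$ this is clear. For $k\geq1$ it follows from $|a_0a_1|\leq t_0$ and $50t_{k-1}+t_0\leq t_k$. Let $K$ be the map given by tameness of $B(a_0,t_k)$ at mesh $A^ks$, and set $h_\tau=-Kh_{\partial\tau}$. Summing \eqref{eq:zigzag} over the faces of $\tau$ gives $\partial h_{\partial\tau}\equiv(-1)^kh_{\partial\tau}\partial$. Therefore
$$\partial h_\tau\equiv-h_{\partial\tau}+K\partial h_{\partial\tau}\equiv-h_{\partial\tau}-(-1)^kh_\tau\partial,$$
which is \eqref{eq:zigzag} for $\tau$.

Now let $\sigma=(x_0,\dots,x_m)$ be a simplex in $B(y,\rho)$ with $\diam\sigma\leq s$ and $m\leq n$. Put $\tau_k=(\pi x_0,\dots,\pi x_k)$. All vertices of $\sigma$ lie in $U_{\tau_k}$, so we may define
$$h\sigma=\sum_{k=0}^mh_{\tau_k}(x_k,\dots,x_m).$$
There are boundedly many tuples $\tau$. By \eqref{eq:zigzag}, modulo a fixed subspace of bounded dimension, $-\partial h\sigma$ equals
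$$\sum_{k=0}^m\Bigl((-1)^kh_{\tau_k}\partial(x_k,\dots,x_m)+h_{\partial\tau_k}(x_k,\dots,x_m)\Bigr).$$
For $k<m$, the term that deletes $x_k$ in the first expression cancels the term that deletes the last entry of $\tau_{k+1}$ in the second. The second expression for $k=0$ is $-\sigma$, and the remaining terms add up to $h\partial\sigma$. Thus $\partial h+h\partial\equiv1$.

Each $h_\tau$ is a bounded sum of products of at most $n+1$ maps of norm at most $(2+\rho/s)^A$. This gives the norm bound. Finally, the vertices of $h\sigma$ lie within $50t_n+u\leq51\epsilon\rho$ of $x_0$.
\end{proof}

\subsection{Whitney forms and telescoping}

For $j\geq0$ put $r_j=2^{-j}$ and choose an $r_j$-net $N_j$ of $M$. We regard the sets $N_j$ as disjoint. Choose smooth partitions of unity $\{\phi_a\}_{a\in N_j}$ with $\operatorname{supp}\phi_a\subset B(a,2r_j)$ and $|d\phi_a|\leq C/r_j$. Let $\cK_j$ be the set of simplices with vertices in $N_j\sqcup N_{j+1}$, of dimension at most $n+1$ and diameter at most $4r_j$. It has at most $Cr_j^{-n}$ elements, and at most $C$ of them lie in any given ball of radius $2r_j$.

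\begin{definition}\label{def:real}
A \emph{realization from level $J$} assigns to each $k$-simplex $\sigma$ in $\bigcup_{j\geq J}\cK_j$ a linear functional $I_\sigma$ on smooth $k$-forms, subject to the following conditions.
\begin{itemize}
\item $I_a(1)=1$ for every vertex $a$.
\item $I_\sigma(d\alpha)=I_{\partial\sigma}(\alpha)$. For $k=n+1$ this means $I_{\partial\sigma}=0$.
\item For some $K$ independent of $j$, and all $\sigma=(a_0,\dots,a_k)\in\cK_j$,
$$|I_\sigma(\omega)|\leq Kr_j^k\sup_{B(a_0,Kr_j)}|\omega|.$$
\end{itemize}
For a $p$-form $\omega$, let $m_j\omega(x)$ be the maximum of $|I_\sigma(\omega)|$ over the $p$-simplices $\sigma\in\cK_j$ that lie in $B(x,2r_j)$.
\end{definition}

\begin{lemma}[Telescoping lemma]\label{lem:telescope}
Given a realization from level $J$, there are linear operators $P_j$ and $H_j$ on smooth forms, for $j\geq J$, with the following properties. The operator $P_j$ commutes with $d$ and has rank at most $Cr_j^{-n}$. For every $p$-form $\omega$,
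\begin{equation}\label{eq:PH}
|P_j\omega|\leq Cr_j^{-p}\,m_j\omega,\qquad|H_j\omega|\leq Cr_j^{1-p}\,m_j\omega.
\end{equation}
If $\omega$ is closed and $p\geq1$, then for every $j\geq J$
\begin{equation}\label{eq:telescope}
\omega=P_j\omega+d\sum_{i\geq j}H_i\omega.
\end{equation}
The series converges uniformly, and its differential is taken in the sense of distributions.
\end{lemma}

\begin{proof}
A \emph{$p$-cochain} is a real function $F$ on $p$-simplices, and $\delta F=F\circ\partial$. Define
\begin{equation}\label{eq:whitney}
W_jF=\sum_{a_0,\dots,a_p\in N_j}F(a_0,\dots,a_p)\,\phi_{a_0}\,d\phi_{a_1}\wedge\dots\wedge d\phi_{a_p}.
\end{equation}
At a point $x$, only simplices in $B(x,2r_j)$ contribute. The identities $\sum\phi_a=1$ and $\sum d\phi_a=0$ give $dW_jF=W_j\delta F$. Let $I\omega$ be the cochain $\sigma\mapsto I_\sigma(\omega)$ and put $P_j=W_jI$. Then $P_j$ commutes with $d$ and satisfies the stated rank and size bounds.

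On $M\times[0,1]$, the functions $(1-t)\phi_a$ for $a\in N_j$ and $t\phi_a$ for $a\in N_{j+1}$ form a partition of unity. Define $\widetilde W_j$ from this partition as in \eqref{eq:whitney}, and put
$$H_j\omega=\int_0^1\iota_{\partial_t}\widetilde W_jI\omega\,dt.$$
Each term contains $p-1$ spatial differentials, which gives the second bound in \eqref{eq:PH}. If $\omega$ is closed, then so is $\widetilde W_jI\omega$, and the homotopy formula gives
$$P_{j+1}\omega-P_j\omega=dH_j\omega.$$
Also $|H_j\omega|\leq CKr_j\|\omega\|_\infty$, so the series converges uniformly.

It remains to show that $P_j\omega\to\omega$ in distributions for every smooth form $\omega$. For a smooth function $f$ and a smooth form $\beta$, the last condition in Definition \ref{def:real} gives
$$P_j(f\beta)(x)-f(x)P_j\beta(x)=P_j\bigl((f-f(x))\beta\bigr)(x)\to0$$
uniformly in $x$. Since $P_j1=1$, the claim holds in degree zero. If it holds for $\alpha$, then $P_j(f\,d\alpha)=f\,dP_j\alpha+o(1)\to f\,d\alpha$. Every form of positive degree is a finite sum of forms $f\,d\alpha$, so induction on the degree finishes the proof.
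\end{proof}

\section{Construction of primitives}\label{sec:construction}

We first solve a discrete equation with no assumption on the volume. We then solve $d\beta=\omega$ in the supremum norm, and at the end we prove the pointwise estimate.

\subsection{Descent through the collapsing scales}\label{sec:descent}

Let $\nu(z,R)$ be the largest number of minimizing geodesics from $z$, each of length at least $R$, whose pairwise angles at $z$ are at least $\pi/3$. A packing argument in $T_zM$ gives $0\leq\nu\leq3^n$. Define the \emph{type} of $B(x,r)$ to be
$$\min\{\nu(z,100r):z\in B(x,4r)\}.$$

\begin{lemma}\label{lem:descent}
Let $B(x,r)$ have type at least $k$, where $r\leq1/100$, and let $s>0$. Then there are a ball $B(y,\rho)\subset B(x,4r)$ with $\rho\leq r$, and a $(25r)^{-1}$-deformation of duration at most $40r$ that carries $B(x,r)$ into $B(y,\rho)$, such that one of the following holds.
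\begin{enumerate}
\item $\rho\leq s$.
\item Every ball $B(a,t)$ with $a\in B(y,\rho)$ and $t\leq\rho/200$ has type at least $k+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R=100r$. This radius stays fixed throughout the proof. Call a point $q$ \emph{critical for $z$} if
$$|qa|\geq|za|-\tfrac14|qz|\qquad\text{for all $a$ with }|za|\geq R.$$
Start with $(y,\rho)=(x,r)$. Suppose that $\rho>s$ and that some $z\in B(y,2\rho)$ has no critical point $q$ with $\rho/2\leq|qz|\leq4\rho$. Define
$$f=\min\Bigl\{0,\ \inf_{|za|\geq R}\bigl(f_{a,R/2}-|za|\bigr)\Bigr\},$$
where $\inf\emptyset=+\infty$. This function is $1$-Lipschitz and $(4/R)$-concave, and $f(z)=0$. If $\rho/2\leq|qz|\leq4\rho$, then $f_{a,R/2}(q)=|qa|$ for all $a$ in the infimum, and so $f(q)<-|qz|/4$.

Let $u(t)$ be the distance from $z$ along a trajectory of $f$. By \eqref{eq:evi},
$$u'\leq-\frac14+\frac{2u}{R}\leq-\frac18$$
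at almost every time when $\rho/2\leq u\leq4\rho$. Hence in time $20\rho$ the flow carries $B(y,\rho)\subset B(z,3\rho)$ into $B(z,\rho/2)$. Replace $(y,\rho)$ by $(z,\rho/2)$ and repeat.

The process stops after finitely many steps. Its total duration is at most $40r$, and $|xy|\leq4r-4\rho$ holds throughout. Suppose it stops with $\rho>s$. Then each $z\in B(y,2\rho)\subset B(x,4r)$ has a critical point $q$ at a distance $u\in[\rho/2,4\rho]$. Let $\xi$ be a minimizing direction from $z$ to $q$. Let $\zeta$ be a minimizing direction from $z$ to any point $a$ with $|za|\geq R$. Criticality and \eqref{eq:first} give
$$\langle\xi,\zeta\rangle\leq\frac14+\frac{2u}{R}<\frac12.$$
Thus $\nu(z,\rho/2)\geq\nu(z,R)+1\geq k+1$ for all $z\in B(y,2\rho)$. This implies the second alternative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
We show by downward induction on $k$ that balls of radius at most $1/100$ and type at least $k$ are $A_k$-tame, with $A_k$ depending only on $n$. For $k=3^n+1$ there are no such balls. Assume the statement for $k+1$, and let $A'$ be given by Lemma \ref{lem:doubling} for $A=A_{k+1}$ and $\epsilon=1/200$.

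Take a ball $B(x,r)$ of type at least $k$, with $r\leq 1/100$, and a mesh $s$. Let $\Phi_t$, $0\leq t\leq T$, and $B(y,\rho)$ be given by Lemma \ref{lem:descent}. Each $\Phi_t$ is $5$-Lipschitz, since $e^{40/25}<5$. The trajectories starting in $B(x,r)$ stay in $B(x,41r)$.

Divide $[0,T]$ into at most $1+40r/s$ intervals of length at most $s$. To an interval $[t,t']$ associate the prism operator
$$(x_0,\dots,x_m)\mapsto-\sum_{i=0}^m(-1)^i(\Phi_tx_0,\dots,\Phi_tx_i,\Phi_{t'}x_i,\dots,\Phi_{t'}x_m).$$
Let $\Pi$ be the sum of these operators, and let $\Psi$ be the chain map induced by $\Phi_T$. Then $\partial\Pi+\Pi\partial=1-\Psi$. On chains of mesh $s$, the map $\Pi$ takes values of mesh $6s$ and has norm at most $(n+1)(1+40r/s)$. The map $\Psi$ has norm one and takes values in $C_*(B(y,\rho),5s)$.

If $5s\leq\rho/A'$, then the second alternative of Lemma \ref{lem:descent} holds. In this case let $h'$ be the map on $C_*(B(y,\rho),5s)$ given by Lemma \ref{lem:doubling}. Otherwise let $h'$ be the cone with apex $y$, whose values have mesh $2\rho<10A's$. In both cases $h=\Pi+h'\Psi$ takes values in chains in $B(x,50r)$, and
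$$1-\partial h-h\partial=(1-\partial h'-h'\partial)\Psi$$
has rank at most $A'$. The required mesh and norm bounds hold for a suitable $A_k$ depending only on $n$ and $A'$.
\end{proof}

We say that a cochain is \emph{supported in} a set if it vanishes on every simplex whose first vertex is outside that set.

\begin{corollary}\label{cor:cofill}
There is $A=A(n,D)\geq2$ with the following property. Let $1\leq p\leq n$, $0<r\leq2D$ and $0<s\leq r/A$. Let $G$ be a $(p-1)$-cochain on the simplices of diameter at most $As$. Suppose that $G$ is supported in $B(x,r)$ and that $|\delta G|\leq1$. Then there is a $(p-1)$-cochain $G'$, supported in $B(x,2r)$, such that on simplices of diameter at most $s$
$$\delta G'=\delta G\qquad\text{and}\qquad|G'|\leq(r/s)^A.$$
\end{corollary}

\begin{proof}
By Theorem \ref{thm:tame}, we may apply Lemma \ref{lem:doubling} to $B(x,3r)$ with $\epsilon=1/(600D)$. We take $A\geq A'$. Let $h$ be the resulting map and let $g=1-\partial h-h\partial$. Then $\partial g=g\partial$, and $g$ has rank at most $C$. Since $r/s\geq2$, the norms of $h$, $g$ and $\partial g$ are at most $\Theta=(r/s)^C$. All vertices of $h\sigma$ and $g\sigma$ lie within $r/2+s\leq r$ of the first vertex of $\sigma$. Put $F=\delta G$.

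Let $Q(\tau,\sigma)$ be the coefficient of $\tau$ in $\partial g\sigma$. Here $\sigma$ runs over the basis of $C_p(B(x,3r),s)$, and $\tau$ runs over the $(p-1)$-simplices whose first vertex is in $B(x,r)$. This integer matrix has finitely supported columns, entries of size at most $\Theta$, and rank $m\leq C$.

Choose a nonsingular $m\times m$ minor, with rows $\tau_i$ and columns $\sigma_j$. There is a cochain $G''$, vanishing off the $\tau_i$, such that
$$G''(\partial g\sigma_j)=G(\partial g\sigma_j)=F(g\sigma_j),\qquad1\leq j\leq m.$$
(If $m=0$, take $G''=0$.) The right-hand sides have size at most $\Theta$, and the determinant is a nonzero integer. Cramer's rule therefore gives $|G''|\leq m!\,\Theta^m$. The chosen columns span all columns of $Q$, and both $G$ and $G''$ are supported in $B(x,r)$. Hence $G''(\partial g\sigma)=F(g\sigma)$ for every $\sigma$.

Define $G'=F\circ h+G''\circ g$ on simplices in $B(x,3r)$ of diameter at most $s$, and let $G'=0$ on all others. This cochain is supported in $B(x,2r)$. It is bounded by $\Theta+m!\,\Theta^{m+1}$, which is at most $(r/s)^A$ if $A$ is large. For a $p$-simplex $\sigma$ in $B(x,3r)$ of diameter at most $s$,
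$$G'(\partial\sigma)=F(h\partial\sigma)+F(g\sigma)=F(\sigma)-F(\partial h\sigma)=F(\sigma).$$
Any other $p$-simplex of diameter at most $s$ has all its vertices outside $B(x,2r)$, so both $\delta G'$ and $F$ vanish on it.
\end{proof}

\subsection{Contracting small balls}\label{sec:contract}

For the rest of Section \ref{sec:construction} assume that $M\in\cM(n,D,v)$. The letter $L$ denotes a quantity of the form $Cv^{-\gamma}\geq1$, with $C$ and $\gamma$ depending only on $n$ and $D$. It may change between occurrences.

\begin{lemma}\label{lem:contract}
Let $r\leq cv^2$. For every $x\in M$ there is a homotopy $\Phi_t\colon B(x,r)\to M$, $0\leq t\leq T$, from the inclusion to a constant map, with $T\leq Cr/v$. It is $1$-Lipschitz in $t$, and each $\Phi_t$ is $2$-Lipschitz.
\end{lemma}

\begin{proof}
\emph{Finding a direction.} Fix $z\in M$, a unit vector $\xi\in T_zM$ and $0<\epsilon<1$. Consider the points reached from $z$ by minimizing geodesics whose initial direction $\zeta$ satisfies $|\langle\xi,\zeta\rangle|<\epsilon$. By volume comparison in polar coordinates they have volume at most $C\epsilon$, and so does $B(z,\epsilon)$. Fix $\epsilon=cv$ with $c$ small. Then for any $z$ and $\xi$ there is a point $a$ with $|za|\geq\epsilon$, and a minimizing direction $\zeta$ from $z$ to $a$, such that $|\langle\xi,\zeta\rangle|\geq\epsilon$. Put $\Lambda=2/\epsilon$.

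\emph{Bringing two points together.} Suppose that $0<|yy'|=2\ell\leq\epsilon^2/64$. Let $z$ be the midpoint of a minimizing geodesic from $y$ to $y'$, and let $\xi$ be its direction at $z$ towards $y$. Choose $a$ and $\zeta$ as above. After exchanging $y$ and $y'$ if necessary, $\langle\xi,\zeta\rangle\geq\epsilon$.

The function $f=\min\{f_{a,\epsilon},|za|\}$ is $1$-Lipschitz and $\Lambda$-concave, and it attains its maximum at $z$. By \eqref{eq:first}, $f(y)\leq f(z)-\epsilon\ell/2$. Let $y_t$ and $y'_t$ be the trajectories of $y$ and $y'$, for $0\leq t\leq\epsilon\ell/4$. They stay within $2\ell$ of $z$, and $f(y_t)\leq f(z)-\epsilon\ell/4$. Since $4\Lambda\ell^2\leq\epsilon\ell/16$, inequality \eqref{eq:evi} gives
$$\frac{d}{dt}\bigl(|y_tz|^2+|y'_tz|^2\bigr)\leq-\frac{\epsilon\ell}{2}+\frac{\epsilon\ell}{8}=-\frac{3\epsilon\ell}{8}.$$
At time $t=\epsilon\ell/4$ we obtain
$$|y_ty'_t|^2\leq2\bigl(|y_tz|^2+|y'_tz|^2\bigr)\leq4\ell^2\bigl(1-3\epsilon^2/64\bigr).$$
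So a flow of duration $\epsilon|yy'|/8$ multiplies the distance by at most $1-\epsilon^2/50$. We repeat this and sum a geometric series. The two points can thus be brought arbitrarily close by a $\Lambda$-deformation of duration at most $7|yy'|/\epsilon$.

\emph{Shrinking the ball.} Let $m=m(n)$ bound the size of a $(t/8)$-net in a ball of radius $t\leq1$. Choose the constant in the statement so that
$$2r\leq\epsilon^2/64\qquad\text{and}\qquad28m\Lambda r/\epsilon\leq\log2.$$
Then every $\Lambda$-deformation of duration at most $28mr/\epsilon$ is $2$-Lipschitz, as are all its portions.

Take an $(r/8)$-net of $B(x,r)$. For each net point in turn, bring its current image within $r/8$ of the current image of $x$. Each stage starts with two points at distance at most $2r$, so all stages together take time at most $14mr/\epsilon$. At the end, the images of all net points are within $r/4$ of the image of $x$. The image of $B(x,r)$ therefore lies in a ball of radius $r/2$.

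Repeat this with the radii $r/2,r/4,\dots$. The total duration $T$ is at most $28mr/\epsilon$. The trajectories are $1$-Lipschitz, so the homotopy extends to time $T$, where it is constant on $B(x,r)$.
\end{proof}

\begin{corollary}\label{cor:simplices}
There is $L_0=Cv^{-\gamma}\geq1$ with the following property. Each simplex $\sigma=(x_0,\dots,x_k)$ with $k\leq n+1$ and $\diam\sigma\leq1/L_0$ is spanned by a Lipschitz singular simplex $\Delta_\sigma$, compatibly with taking faces, such that
\begin{equation}\label{eq:simplex}
\Bigl|\int_{\Delta_\sigma}\omega\Bigr|\leq L_0(\diam\sigma)^k\sup_{B(x_0,L_0\diam\sigma)}|\omega|
\end{equation}
for every smooth $k$-form $\omega$.
\end{corollary}

\begin{proof}
We construct $\Delta_\sigma$ with Lipschitz constant at most $L\diam\sigma$, by induction on $k$. If $\diam\sigma=0$, take the constant map. Otherwise the faces define a map $b$ on the boundary of the standard $k$-simplex. It is $r$-Lipschitz and has image in $B(x_0,r)$, where $r=L\diam\sigma$. If $L_0$ is large enough, Lemma \ref{lem:contract} applies to this ball. With $o$ the barycenter, put
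$$\Delta_\sigma\bigl(o+t(y-o)\bigr)=\Phi_{T\min\{1,\,2-2t\}}(b(y))$$
for boundary points $y$ and $0\leq t\leq1$. This map extends $b$, is constant for $t\leq1/2$, and is $C(r+T)$-Lipschitz. The induction has only $n+1$ steps, so the constants keep the required form. Estimate \eqref{eq:simplex} follows from the Lipschitz bound.
\end{proof}

\subsection{Bounded primitives}

\begin{theorem}\label{thm:sup}
Let $0<r\leq D$, and let $\omega=d\alpha$, where $\alpha$ is a smooth form supported in $B(x,r)$. Then $\omega=d\beta$ for a smooth form $\beta$ that is supported in $B(x,6r)$ and satisfies
$$\|\beta\|_\infty\leq Lr\|\omega\|_\infty.$$
\end{theorem}

\begin{proof}
We may assume that $\|\omega\|_\infty=1$. Let $p$ be the degree of $\omega$. Take $A$ and $L_0$ from Corollaries \ref{cor:cofill} and \ref{cor:simplices}. Let $J$ be the least integer for which $s=4r_J$ is at most $r/(DAL_0)$. Then
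$$As\leq1/L_0,\qquad L_0As\leq r,\qquad r/s\leq L.$$

By Stokes' theorem and \eqref{eq:simplex}, integration over the simplices $\Delta_\sigma$ is a realization from level $J$. Apply Lemma \ref{lem:telescope} to it. For $j\geq J$, the form $H_j\omega$ is supported in $B(x,3r)$ and is bounded by $Lr_j$.

It remains to treat $P_J\omega=W_JI\omega$. On $(p-1)$-simplices of diameter at most $As$, define $G(\sigma)=\int_{\Delta_\sigma}\alpha$. This cochain is supported in $B(x,2r)$. Its coboundary $\delta G(\sigma)=\int_{\Delta_\sigma}\omega$ is bounded by $L_0(As)^p$. Corollary \ref{cor:cofill} gives a cochain $G'$, supported in $B(x,4r)$, with $\delta G'=I\omega$ on $\cK_J$ and
$$|G'|\leq(2r/s)^AL_0(As)^p\leq Ls^p.$$
Hence $P_J\omega=dW_JG'$ and $|W_JG'|\leq Ls$.

By \eqref{eq:telescope}, the continuous form $W_JG'+\sum_{j\geq J}H_j\omega$ is a primitive of $\omega$. It is supported in $B(x,5r)$ and bounded by $Lr$. Lemma \ref{lem:smooth} replaces it by a smooth one.
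\end{proof}

We now use this theorem to build a second realization, which is controlled by averages instead of suprema.

\begin{lemma}\label{lem:diffuse}
Suppose that $M$ is oriented. There is a realization from a level $J$ with $r_J\geq1/L$ such that
\begin{equation}\label{eq:diffuse}
|I_\sigma(\omega)|\leq Lr_j^{k-n}\int_{B(a_0,Lr_j)}|\omega|
\end{equation}
for all $j\geq J$ and all $\sigma=(a_0,\dots,a_k)\in\cK_j$.
\end{lemma}

\begin{proof}
For open sets $U\subset M$, Poincar\'e duality gives isomorphisms $H_c^{n-i}(U)\cong H_i(U;\R)$ that commute with the maps induced by inclusions. If $r\leq1/L$, Lemma \ref{lem:contract} shows that the open ball of radius $2r$ is contractible inside the concentric open ball of radius $Lr$. Now let $E$ be a closed smooth form supported in $B(x,r)$, with integral zero if its degree is $n$. It follows that $E$ has a primitive supported in $B(x,Lr)$. In degree zero this means that $E=0$. Applying Theorem \ref{thm:sup}, we find a smooth form $E'$ with
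\begin{equation}\label{eq:local}
dE'=E,\qquad\operatorname{supp}E'\subset B(x,Lr),\qquad\|E'\|_\infty\leq Lr\|E\|_\infty.
\end{equation}

By induction on $k$, we assign to each $k$-simplex $\sigma\in\cK_j$ a smooth $(n-k)$-form $E_\sigma$ with
$$\operatorname{supp}E_\sigma\subset B(a_0,Lr_j),\qquad\|E_\sigma\|_\infty\leq Lr_j^{k-n}.$$
A simplex belongs to at most two consecutive sets $\cK_j$, so a single choice serves for both. For a vertex $a\in N_j$, take an $n$-form of integral one that is supported in $B(a,r_j)$ and bounded by $Cv^{-1}r_j^{-n}$. The lower bound on volumes of balls makes this possible.

For $k\geq1$ we solve $dE_\sigma=(-1)^kE_{\partial\sigma}$ using \eqref{eq:local}. The right-hand side has integral zero when $k=1$, and it is closed when $k\geq2$ because $\partial\partial\sigma=0$. When $k=n+1$ it vanishes, and we put $E_\sigma=0$. There are $n+1$ steps, and each enlarges the radii and the bounds by a factor of the form $L$. All steps are therefore permitted for $j\geq J$, for some $J$ with $r_J\geq1/L$.

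Define $I_\sigma(\omega)=\int_M\omega\wedge E_\sigma$. Then $I_a(1)=1$, and Stokes' theorem gives
$$I_\sigma(d\alpha)=(-1)^k\int_M\alpha\wedge dE_\sigma=I_{\partial\sigma}(\alpha).$$
The bounds on $E_\sigma$ give \eqref{eq:diffuse}. Together with the upper bound on volumes of balls, \eqref{eq:diffuse} implies the last condition in Definition \ref{def:real}.
\end{proof}

\subsection{Proofs of main theorems}

We may assume that $M$ is oriented. Indeed, if $M$ is not orientable, its orientation cover belongs to $\cM(n,4D,v)$. Eigenforms lift to the cover. A primitive of a lifted form can be averaged over the deck group, and \eqref{eq:riesz} descends because the covering map does not increase distances.

Let $P_j$ and $H_j$ be the operators associated with the realization in Lemma \ref{lem:diffuse}. By \eqref{eq:PH} and \eqref{eq:diffuse},
\begin{equation}\label{eq:kernels}
\|P_J\omega\|_\infty\leq L\|\omega\|_{L^1},\qquad|H_j\omega(x)|\leq Lr_j^{1-n}\int_{B(x,Lr_j)}|\omega|.
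\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:primitive}]
Let $\omega\neq0$ be exact. Then $P_J\omega$ is exact as well. Theorem \ref{thm:sup}, applied with $r=D$, gives a primitive $\beta$ of $P_J\omega$ with $\|\beta\|_\infty\leq L\|\omega\|_{L^1}$. By \eqref{eq:telescope}, the form
$$\eta_0=\beta+\sum_{j\geq J}H_j\omega$$
is a continuous primitive of $\omega$. Since $n\geq2$, for $x\neq y$ we have
$$\sum_{j:\ Lr_j\geq|xy|}r_j^{1-n}\leq2L^{n-1}|xy|^{1-n}.$$
Also $1\leq D^{n-1}|xy|^{1-n}$. Hence \eqref{eq:kernels} shows that $\eta_0$ satisfies \eqref{eq:riesz}. The right-hand side of \eqref{eq:riesz} has a positive lower bound on $M$, so Lemma \ref{lem:smooth} gives a smooth primitive $\eta$ that satisfies it with twice the constant.

The kernel $|xy|^{1-n}$ is symmetric, and its integral in either variable is at most $C$. The $L^q$ bounds follow from Schur's test.
\end{proof}

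\begin{proof}[Proof of Theorem \ref{thm:eigen}]
Fix $1\leq p\leq n$, and let $\mu_1\leq\mu_2\leq\dots$ be the eigenvalues on exact $p$-forms. Let $V_k$ be the span of the first $k$ corresponding eigenforms. If $0\neq\omega\in V_k$ and $\eta$ is any continuous primitive of $\omega$, then
\begin{equation}\label{eq:rayleigh}
\|\omega\|_{L^2}^2=\langle\eta,d^*\omega\rangle\leq\sqrt{\mu_k}\,\|\eta\|_{L^2}\|\omega\|_{L^2}.
\end{equation}
Theorem \ref{thm:primitive} thus gives $\mu_1\geq1/L$.

Fix $C_1$ such that each $P_j$ has rank at most $C_1r_j^{-n}$. If $k\leq C_1r_J^{-n}$, then $k^{2/n}\leq L$, and so $\mu_k\geq\mu_1\geq k^{2/n}/L$. Otherwise let $j\geq J$ be the largest integer with $k>C_1r_j^{-n}$. There is a nonzero $\omega\in V_k$ with $P_j\omega=0$. By \eqref{eq:telescope}, it has the primitive $\eta=\sum_{i\geq j}H_i\omega$. Schur's test applied to \eqref{eq:kernels} gives
$$\|\eta\|_{L^2}\leq L\sum_{i\geq j}r_i\,\|\omega\|_{L^2}\leq2Lr_j\|\omega\|_{L^2}.$$
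The choice of $j$ ensures $r_j\leq Ck^{-1/n}$, so \eqref{eq:rayleigh} again yields $\mu_k\geq k^{2/n}/L$.

By the Hodge decomposition, the positive spectrum on $p$-forms is the union, with multiplicities, of the spectra on exact $p$-forms and on exact $(p+1)$-forms. At least half of its first $k$ elements come from one of these two lists. Therefore $\lambda_{p,k}(M)\geq(k/2)^{2/n}/L$ for all $0\leq p\leq n$.
\end{proof}

\section{Appendix}

\subsection{Smoothing a primitive}

The following is a form of de Rham's regularization \cite{derham}. It is applied to one manifold at a time, so no uniformity is needed.

\begin{lemma}\label{lem:smooth}
Let $\beta$ be a continuous form on $M$ whose distributional differential $\omega$ is smooth, and let $\epsilon>0$. Then there is a smooth form $\beta'$, supported within distance $\epsilon$ of the support of $\beta$, such that $d\beta'=\omega$ and $\|\beta'-\beta\|_\infty<\epsilon$.
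\end{lemma}

\begin{proof}
Choose smooth vector fields $X_1,\dots,X_N$ that span every tangent space. For $y\in\R^N$ put $X_y=\sum y_iX_i$, and let $g_y$ be the time-one map of $X_y$. For a smooth probability density $\mu$ supported near the origin, define
$$R\beta=\int g_y^*\beta\,d\mu(y),\qquad S\omega=\int\!\!\int_0^1g_{ty}^*\,\iota_{X_y}\omega\,dt\,d\mu(y).$$
The form $S\omega$ is smooth. So is $R\beta$, because $y\mapsto g_y(x)$ is a submersion near the origin for every $x$. We have $dR\beta=R\omega$, and Cartan's formula gives $dS\omega=R\omega-\omega$. Thus $\beta'=R\beta-S\omega$ is a primitive of $\omega$. As the support of $\mu$ shrinks to the origin, $R\beta\to\beta$ and $S\omega\to0$ uniformly, and the support condition is eventually satisfied.
\end{proof}

\begin{thebibliography}{99}

\bibitem{annetak} C.~Ann\'e and J.~Takahashi, \emph{Small eigenvalues of the Hodge-Laplacian with sectional curvature bounded below}, preprint (2025).

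\bibitem{bm} A.~Bhattacharya and S.~Maity, \emph{A Cheng-type eigenvalue-comparison theorem for the Hodge Laplacian}, arXiv:2603.10633 (2026).

\bibitem{bmt} A.~Bhattacharya, S.~Maity, and A.~Tiwari, \emph{Eigenvalue estimates of the Hodge Laplacian under lower Ricci curvature bound}, arXiv:2602.11913 (2026).

\bibitem{ct} S.~Chanillo and F.~Treves, \emph{On the lowest eigenvalue of the Hodge Laplacian}, J. Differential Geom. \textbf{45} (1997), 273--287.

\bibitem{cc90} B.~Colbois and G.~Courtois, \emph{A note on the first nonzero eigenvalue of the Laplacian acting on $p$-forms}, Manuscripta Math. \textbf{68} (1990), 143--160.

\bibitem{cc00} B.~Colbois and G.~Courtois, \emph{Petites valeurs propres et classe d'Euler des $S^1$-fibr\'es}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000), 611--645.

\bibitem{cm} A.~Connes and H.~Moscovici, \emph{Cyclic cohomology, the Novikov conjecture and hyperbolic groups}, Topology \textbf{29} (1990), 345--388.

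\bibitem{derham} G.~de Rham, \emph{Differentiable manifolds}, Springer, 1984.

\bibitem{eb} S.~Eriksson-Bique, \emph{Quantitative bi-Lipschitz embeddings of bounded curvature manifolds and orbifolds}, Geom. Topol. \textbf{22} (2018), 1961--2026; arXiv:1507.08211.

\bibitem{fmy} T.~Fujioka, A.~Mitsuishi, and T.~Yamaguchi, \emph{Lipschitz homotopy convergence of Alexandrov spaces II}, preprint (2023).

\bibitem{gromov} M.~Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. \textbf{56} (1981), 179--195.

\bibitem{gp} K.~Grove and P.~Petersen, \emph{Bounding homotopy types by geometry}, Ann. of Math. \textbf{128} (1988), 195--206.

\bibitem{hm} S.~Honda and A.~Mondino, \emph{Poincar\'e inequality for one-forms on four manifolds with bounded Ricci curvature}, Arch. Math. (2025).

\bibitem{huangzhang} T.~Huang and P.~Zhang, \emph{Schr\"odinger operators, integral curvature, and the Euler characteristic of Riemannian manifolds}, arXiv:2601.12440 (2026).

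\bibitem{il} T.~Iwaniec and A.~Lutoborski, \emph{Integral estimates for null Lagrangians}, Arch. Rational Mech. Anal. \textbf{125} (1993), 25--79.

\bibitem{liyau} P.~Li and S.-T.~Yau, \emph{Estimates of eigenvalues of a compact Riemannian manifold}, Proc. Sympos. Pure Math. \textbf{36} (1980), 205--239.

\bibitem{lott02} J.~Lott, \emph{Collapsing and the differential form Laplacian: the case of a smooth limit space}, Duke Math. J. \textbf{114} (2002), 267--306.

\bibitem{lott04} J.~Lott, \emph{Remark about the spectrum of the $p$-form Laplacian under a collapse with curvature bounded below}, Proc. Amer. Math. Soc. \textbf{132} (2004), 911--918.

\bibitem{lott18} J.~Lott, \emph{Eigenvalue estimates and differential form Laplacians on Alexandrov spaces}, Math. Ann. \textbf{371} (2018), 1737--1767.

\bibitem{mantuano} T.~Mantuano, \emph{Discretization of Riemannian manifolds applied to the Hodge Laplacian}, Amer. J. Math. \textbf{130} (2008), 1477--1508.

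\bibitem{my} A.~Mitsuishi and T.~Yamaguchi, \emph{Locally Lipschitz contractibility of Alexandrov spaces and its applications}, Pacific J. Math. \textbf{270} (2014), 393--421.

\bibitem{petrunin} A.~Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surveys in Differential Geometry, vol.~XI, International Press, 2007, pp.~137--201.

\bibitem{semmes} S.~Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. \textbf{2} (1996), 155--295.

\bibitem{weiss} M.~Weiss, \emph{Curvature and finite domination}, Proc. Amer. Math. Soc. \textbf{124} (1996), 615--622.

\bibitem{whitney} H.~Whitney, \emph{Geometric integration theory}, Princeton University Press, 1957.

\end{thebibliography}

\end{document}
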